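# Binary digits and the cohomology of the Steenrod algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every line of the mod 2 Adams $E_2$-term is determined by a finite computation. The group $\mathrm{Ext}_A^{s,t}(\mathbb F_2,\mathbb F_2)$ vanishes when $t$ has at least $2s$ nonzero binary digits, and it satisfies a Künneth formula across any run of $2s-1$ zero digits. It follows that each line has finitely many $Sq^0$-families of indecomposables, that its dimensions are bounded, and that Hưng's conjecture on $Sq^0$ holds. We prove a parallel Künneth formula for the Peterson hit problem. Together, the two formulas reduce Singer's transfer in each rank to finitely many degrees. They also show that it is not surjective in any rank $k\ge4$, even after inverting $Sq^0$.

## 1. Introduction

Let $A$ be the mod 2 Steenrod algebra, and put $\mathrm{Ext}^{s,t}=\mathrm{Ext}_A^{s,t}(\mathbb F_2,\mathbb F_2)$. Let $\alpha(t)$ be the number of ones in the binary expansion of $t$. For a finite-dimensional $\mathbb F_2$-vector space $V$, let $H(V)_t$ be the $A$-annihilated part of $H_{t-\dim V}(BV)$. Singer's transfer [Si]
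$$Tr^{k,t}:\ \big(H(\mathbb F_2^k)_t\big)_{GL_k}\longrightarrow \mathrm{Ext}^{k,t}$$
is multiplicative and commutes with $Sq^0$ [B, Mi]. We write $Tr_k=\bigoplus_t Tr^{k,t}$.

### Previous results

The source of the transfer obeys simple binary rules. It vanishes for $\alpha(t)>k$ by Wood's theorem [W], and $Sq^0$ is eventually an isomorphism on it [K, H]. One would like to know whether Ext behaves in the same way. Two conjectures in the problem list [PS] make this precise:

* **Hưng's conjecture.** For each $s$ there is an $r$ such that all iterates of $Sq^0$ are injective on $(Sq^0)^r\mathrm{Ext}^{s,*}$.
* **Kuhn's conjecture.** $\mathrm{Ext}^{s,t}=0$ if $\alpha(t)>s$.

The lines $s\le5$ are known by explicit computation, completed by Lin [L] and Chen [C]. For arbitrary $s$, Davis [D] proved that multiplication by $h_i$ is injective in a given bidegree once $i$ is large. To my knowledge, for general $s$ no bound depending only on $s$ was known for $\alpha(t)$, for $\dim\mathrm{Ext}^{s,t}$, or for the number of $Sq^0$-families of indecomposables.

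The transfer is an isomorphism for $k\le3$ [Si, B], and it is not onto for $k=5$ [Si]. Bruner, Hà and Hưng [BHH] proved that $Tr_4$ misses every class $g_i\in\mathrm{Ext}^{4,12\cdot2^i}$, $i\geq1$, so that $(Sq^0)^{-1}Tr_4$ is not onto. Hưng [H] showed that $Tr_k$ is not an isomorphism for any $k\ge5$, without deciding in general whether injectivity or surjectivity fails. Singer conjectured that $Tr_k$ is injective. Phúc [P1, P2] reports computer-assisted counterexamples in rank 6. A counterexample in rank 5 announced in [S3] is disputed in [P2].

The hit problem, which is the determination of $H(V)$, is solved for $\dim V\le4$ [K, S1]. In higher rank, inductive formulas are known for special families of degrees [CH, N, S1]. Sum [S2] has recently announced a reduction to finitely many degrees in rank 5.

### New results

**Theorem A.** If $s\ge1$ and $\alpha(t)\ge 2s$, then $\mathrm{Ext}^{s,t}=0$.

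**Theorem B.** Let $s,u\ge1$, $n\ge 0$ and $0\le t_0<2^n$. The map
$$\bigoplus_{i+j=s}\mathrm{Ext}^{i,t_0}\otimes\mathrm{Ext}^{j,u}\longrightarrow\mathrm{Ext}^{s,\,t_0+2^nu},\qquad x\otimes y\mapsto x\cdot(Sq^0)^ny,$$
is injective if $\alpha(u-1)\ge2s-3$. It is bijective if $\alpha(u-1)\ge2s-1$, and in particular if $2^{2s-1}$ divides $u$.

**Corollary C.** Let $s\ge1$.

1. Hưng's conjecture holds, with $r=\max(0,2s-4)$.
2. Modulo decomposables, $\mathrm{Ext}^{s,*}$ is spanned by the $Sq^0$-iterates of classes of internal degree less than $2^{4s^2}$. Bases of the groups $\mathrm{Ext}^{i,t}$ with $i\le s$ and $t<2^{4s^2}$ determine a basis of the whole line $\mathrm{Ext}^{s,*}$.
3. $\dim\mathrm{Ext}^{s,t}\le(2s)^{4s}$ for every $t$.
4. Fix $\varepsilon>0$. For all $n$ outside a set of density zero, every nonzero element of the 2-primary stable stem $\pi_n^S$ has Adams filtration at least $(\frac14-\varepsilon)\log_2n$.

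**Theorem D.** For each $k\geq1$ there is a constant $C(k)$ with the following property. Let $\dim V=k$ and $0\le t_0<2^n$, and let $T$ be a positive multiple of $2^{n+C(k)}$. Then the Pontryagin product induces a $GL(V)$-isomorphism
$$\bigoplus_{U\subseteq V}H(V/U)_{t_0}\otimes H(U)_T\ \xrightarrow{\ \cong\ }\ H(V)_{t_0+T},$$
where the sum is over all subspaces.

**Theorem E.**

1. For each $k$, both the hit problem in rank $k$ and the map $Tr_k$ are determined by finitely many degrees in ranks at most $k$.
2. If $Tr_k$ is not injective, then $Tr_l$ fails to be injective in infinitely many degrees for every $l>k$. The same holds for surjectivity.
3. For every $k\ge4$, neither $Tr_k$ nor $(Sq^0)^{-1}Tr_k$ is surjective.

Granting the computations in [P1] or [P2], Singer's conjecture therefore fails in every rank $k\ge6$. Nothing else in this paper depends on those computations.

Theorem A proves Kuhn's conjecture only up to a factor of two. I do not prove the sharp form, nor the value $r=s-2$ suggested by Hưng.

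Theorems A and B are proved by reading $t$ one binary digit at a time. Each step takes homology over the exterior algebra on the Milnor primitives, in the spirit of generic cohomology [CPSK]. The key point is that strict polynomial functors of a single unstable module are closed under this operation, with control on their polynomial degree.

## 2. Conventions

Modules are graded left modules, bounded below. Put $\mathrm{Tor}_p(M)_t=\mathrm{Tor}^A_{p,t}(\mathbb F_2,M)$ and $Q(M)=M/A^+M$. Elements of $A^+M$ are called *hit*.

For $r\ge1$, let $\rho_{r,i}$ be the Milnor basis element $Sq(0,\dots,0,2^i)$, with $2^i$ in position $r$. The element $\rho_r=\rho_{r,0}$ is primitive and sends a one-dimensional class $x$ to $x^{2^r}$. The $\rho_r$ generate a normal exterior Hopf subalgebra $E\subset A$.

The Verschiebung $v:A\to A$, dual to squaring, identifies $A/\!/E$ with $A$ with its degrees doubled. It sends $\rho_{r,i+1}$ to $\rho_{r,i}$. Let $\Phi M$ denote $M$ with its degrees doubled and with $A$ acting through $v$. The exact functor $\Phi$ induces $Sq^0$ on Ext. Every $A/\!/E$-module is uniquely of the form $\Phi M_0\oplus\Sigma\Phi M_1$.

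Put $H_m^E(M)=\mathrm{Tor}^E_m(\mathbb F_2,M)$. We use the Cartan–Eilenberg spectral sequence
$$\mathrm{Tor}^{A/\!/E}_{p-m}(\mathbb F_2,H_m^E(M))\Longrightarrow\mathrm{Tor}_p(M).\tag{1}$$
A filtration quotient $\Sigma^c\Phi N$ of $H^E_m(M)$ contributes $\mathrm{Tor}_{p-m}(N)_{t'}$ in internal degree $c+2t'$.

The function $\alpha$ is subadditive, and $\alpha(2t+\epsilon)=\alpha(t)+\epsilon$ for $\epsilon\in\{0,1\}$. If $T$ is a positive multiple of $2^N$ and $1\le c\le2^h\le 2^N$, then
$$\alpha(T-c)\ge N-h.\tag{2}$$

## 3. The digit estimate

Let $L\subset\mathbb F_2[x]$ be the span of $x,x^2,x^4,\dots$, and let $W\cong\Phi L$ be the span of $x^2,x^4,\dots$.

Let $\mathcal P_d$ be the abelian category of homogeneous strict polynomial functors of degree $d$ over $\mathbb F_2$. Every object has a resolution by finite sums of the functors $\Gamma^\lambda=\bigotimes_i\Gamma^{\lambda_i}$, where $\sum\lambda_i=d$ and $\Gamma$ denotes divided powers [FS, §2].

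For $F\in\mathcal P_d$, the iterated coproduct $A\to\Gamma^d(A)\to\Gamma^d(\mathrm{End}\,L)$ makes $F(L)$ an $A$-module, concentrated in degrees at least $d$. This construction is studied in [Ha]. It is exact in $F$, preserves tensor products, and takes Frobenius twist to $\Phi$. Also $F(W)=\Phi F(L)$.

Decomposing $F(\mathbb F_2x\oplus W)$ by weight in $x$ gives
$$F(L)=\bigoplus_{a=0}^d\Sigma^aF_a(W),\qquad F_a\in\mathcal P_{d-a}.\tag{3}$$
The sums over $a\le a_0$ are $A$-submodules, with successive quotients $\Sigma^a\Phi F_a(L)$. This is clear for $L^{\otimes d}$, and follows in general by passing to sums and subquotients.

**Lemma 3.1.** For $F\in\mathcal P_d$, the $A$-module $H^E_m(F(L))$ has a finite filtration with quotients $\Sigma^{a-m}\Phi F_{a,m}(L)$, where $0\le a\le d$ and $F_{a,m}\in\mathcal P_{d-a+m}$.

*Proof.* The module $H_1^E(\mathbb F_2)$ is spanned by the $\rho_r$, with the conjugation action. Since $\rho_rW=0$, the map $\rho_r\mapsto\rho_rx$ identifies it with $\Sigma^{-1}W$. The cohomology of $E$ is the symmetric algebra on the dual of this module. Thus we have the standard isomorphism of $A$-modules (compare [R, §4.4])
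$$H^E_m(\mathbb F_2)=\Sigma^{-m}\Gamma^m(W).\tag{4}$$

The algebra $E$ acts trivially on the filtration quotients of (3). That filtration therefore gives a spectral sequence of $A$-modules converging to $H_*^E(F(L))$, with
$$E^1_{a,m}=\Sigma^{a-m}(\Gamma^m\otimes F_a)(W).$$

We compute its differentials with the Koszul complex for $E$. The primitive $\rho_r$ acts on $F(L)$ as the element $x^{2^r}$ of the Lie algebra $W=\mathrm{Hom}(\mathbb F_2x,W)\subset\mathfrak{gl}(L)$. So the Koszul differential is the composite
$$\Gamma^m(W)\otimes F_a(W)\to\Gamma^{m-1}(W)\otimes W\otimes F_a(W)\to\Gamma^{m-1}(W)\otimes F_{a-1}(W).$$
It lowers $a$ by exactly one, so $E^2=E^\infty$. It is also the value at $W$ of a morphism in $\mathcal P_{d-a+m}$. Take $F_{a,m}$ to be the homology of this complex of functors at $\Gamma^m\otimes F_a$. ∎

The quotient with $a=m=0$ lowers neither homological nor polynomial degree. The next lemma deals with it.

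**Lemma 3.2.** Let $F=\Gamma^\lambda\in\mathcal P_d$. Then $H_0^E(F(L))$ has a finite filtration in which each quotient is either $\Sigma^a\Phi F'(L)$ with $a\ge1$ and $F'\in\mathcal P_{d-a}$, or $\Phi\Gamma^{\lambda/2}(L)$. The latter occurs only if all $\lambda_i$ are even.

*Proof.* We have
$$F_{0,0}(W)=\bigotimes_i\Gamma^{\lambda_i}(W)\big/\big(W\cdot\Gamma^{\lambda_i-1}(W)\big).$$
The Verschiebung of the divided power algebra identifies $\Gamma(W)/(W)$ with $\Gamma(W^{(1)})$. If some $\lambda_i$ is odd, then $F_{0,0}=0$ and Lemma 3.1 suffices.

Otherwise, the Verschiebung $\Gamma^\lambda\to(\Gamma^{\lambda/2})^{(1)}$ induces an $A$-linear surjection $H_0^E(F(L))\to\Phi\Gamma^{\lambda/2}(L)$. This map preserves the weight $a$, is given in each weight by a morphism of functors of $W$, and is bijective for $a=0$. Its kernel therefore has a filtration with quotients of the first kind. ∎

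**Proposition 3.3.** Let $F\in\mathcal P_d$ and suppose $\mathrm{Tor}_p(F(L))_t\ne0$. Then
$$\alpha(t-b)\le2p+d-\min(b,1)\qquad\text{for }0\le b\le d.$$

*Proof.* We induct on $N=2p+d$, and for fixed $N$ on $t$. Resolving $F$ shows that $\mathrm{Tor}_{i}(\Gamma^\lambda(L))_t\ne0$ for some $i\le p$ and some $\Gamma^\lambda\in\mathcal P_d$. So we may assume $F=\Gamma^\lambda$.

Apply (1), using Lemma 3.1 for $m\ge1$ and Lemma 3.2 for $m=0$. We obtain $F'\in\mathcal P_{d'}$ with $\mathrm{Tor}_{p'}(F'(L))_{t'}\ne0$, in one of two situations. Put $N'=2p'+d'$.

*Case 1: $p'=p-m$, $d'=d-a+m$ and $t=2t'+a-m$, where $a+m\ge1$.* Here $N'=N-a-m<N$. Put $\beta=b-a+m$, so that $\beta\le d'$ and $t-b=2t'-\beta$.

If $\beta\ge1$, apply the induction hypothesis with $b'=\lceil\beta/2\rceil\in[1,d']$. This gives
$$\alpha(t-b)\le1+\alpha(t'-b')\le N'\le N-1.\tag{5}$$
If $\beta\le0$, apply it with $b'=0$. This gives
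$$\alpha(t-b)\le\alpha(t')-\beta\le N'-\beta=N-2m-b\le N-\min(b,1).$$

*Case 2: $p'=p$, $d'=d/2$ and $t=2t'$.* If $d=0$, then $b=0$ and $\alpha(t)=\alpha(t')$. Either $t=0$, or we use induction on $t$. If $d>0$, then $N'\le N-1$. For $b=0$ we get $\alpha(t)\le N'$. For $b\ge1$ we get $\alpha(t-b)\le1+\alpha(t'-\lceil b/2\rceil)\le N'$. ∎

**Proof of Theorem A.** Suppose $\mathrm{Tor}_s(\mathbb F_2)_t\neq0$ with $s\geq1$, so that $t>0$. Run the preceding argument with $d=b=0$. Case 2 halves $t$ without changing $s$ or $\alpha(t)$, so eventually Case 1 occurs. There $a=0$ and $\beta=m\ge1$, and (5) gives $\alpha(t)\le2s-1$. ∎

## 4. The Künneth formula for Ext

We work in the derived category of complexes of $A$-modules concentrated in nonnegative homological and internal degrees. Define triangulated functors $R_0,R_1$ by
$$\mathbb F_2\otimes^{\mathbf L}_EY=\Phi R_0Y\oplus\Sigma\Phi R_1Y.$$
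Let $Y^{>0}$ be the subcomplex of elements of positive internal degree, and let $Y^0=Y/Y^{>0}$. Both constructions are exact.

Write $t_0=\sum_{i<n}\epsilon_i2^i$ in binary, and put
$$X=R_{\epsilon_{n-1}}\cdots R_{\epsilon_0}\mathbb F_2.$$

**Lemma 4.1.** The map in Theorem B is isomorphic to the map $\mathrm{Ext}_A^{s,u}(X^0,\mathbb F_2)\to\mathrm{Ext}_A^{s,u}(X,\mathbb F_2)$ induced by $X\to X^0$.

*Proof.* Compute $X$ from the minimal free resolution $K$ of $\mathbb F_2$. The functor $R_\epsilon$ sends $\Sigma^{2j+\epsilon}A$ to $\Sigma^jA$ and kills free generators of the other parity. Hence $X$ is a minimal complex of free modules. The projection $\pi:K\to\Sigma^{t_0}\Phi^nX$ matches the generators of $K$ of degree $t_0+2^nu$ with those of $X$ of degree $u$.

It follows that $f\mapsto(\Sigma^{t_0}\Phi^nf)\circ\pi$ is an isomorphism
$$\mathrm{Ext}_A^{s,u}(X,\mathbb F_2)\cong\mathrm{Ext}^{s,t_0+2^nu}.$$
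It carries Yoneda multiplication by $y$ to multiplication by $(Sq^0)^ny$.

By minimality, $X^0$ is a complex of trivial modules with zero differential, and its $i$th term is dual to $\mathrm{Ext}^{i,t_0}$. So $\mathrm{Ext}_A^{*,*}(X^0,\mathbb F_2)$ is the free $\mathrm{Ext}^{*,*}$-module on $\mathrm{Ext}^{*,t_0}$. The lemma follows. ∎

**Lemma 4.2.** If $\mathrm{Tor}_s(X^{>0})_u\ne0$, then $\alpha(u-1)\le2s-2$.

*Proof.* A *cell* is a module $\Sigma^{c-d}F(L)$ placed in homological degree $q$, where $F\in\mathcal P_d$ and $0\le c,d\le q$. Let $\mathcal C$ be the closure, under isomorphisms and extensions, of the cells and the complexes with no homology in homological degrees at most $s$.

We first show that $R_\epsilon$ preserves $\mathcal C$. It preserves extensions and connectivity, so it suffices to consider a cell. Put $d'=d-a+m$. By Lemma 3.1, the homology of $R_\epsilon$ of the cell in degree $q+m$ is filtered by the modules
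$$\Sigma^{c'-d'}F_{a,m}(L)\qquad\text{for which }c+d'=2c'+\epsilon.$$
Here $0\le c',d'\le q+m$, so these are cells. Truncating by homological degree shows that $R_\epsilon$ of the cell lies in $\mathcal C$. Since $\mathbb F_2$ is a cell, $X\in\mathcal C$.

It now suffices to prove the lemma with a cell in place of $X$. Let $M=\Sigma^{c-d}F(L)$ and $p=s-q$, and suppose $\mathrm{Tor}_p(M^{>0})_u\ne0$.

Suppose first that $c\ge1$. Then $q\ge1$ and $M^{>0}=M$. We have $u-1=t-b$, where $\mathrm{Tor}_p(F(L))_t\ne0$ and $b=d-c+1\le d$. If $b\ge1$, Proposition 3.3 gives $\alpha(u-1)\le2p+d-1$. If $b\le0$, it gives $\alpha(u-1)\le\alpha(t)-b\le2p+c-1$. Both bounds are at most $2p+q-1\le2s-2$.

Suppose next that $c=0$. By (3), $M^{>0}$ is filtered by the modules $\Sigma^{a-d}\Phi F_a(L)$ with $a<d$. By (1) and (4), there are $a<d$ and $m\geq0$ such that
$$\mathrm{Tor}_{p-m}\big((\Gamma^m\otimes F_a)(L)\big)_{t'}\ne0,\qquad u=2t'-d',\qquad d'=d-a+m\ge1.$$
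Put $b'=\lceil(d'+1)/2\rceil\in[1,d']$. Then $u-1=2(t'-b')+\epsilon$, where $\epsilon=0$ for odd $d'$ and $\epsilon=1$ for even $d'$. Since $p-m\le s-d'$, Proposition 3.3 gives
$$\alpha(u-1)\le\epsilon+2(s-d')+d'-1\le2s-2.\qquad∎$$

**Proof of Theorem B.** Combine Lemmas 4.1 and 4.2 with the exact sequence
$$\mathrm{Ext}_A^{s-1,u}(X^{>0},\mathbb F_2)\to\mathrm{Ext}_A^{s,u}(X^0,\mathbb F_2)\to\mathrm{Ext}_A^{s,u}(X,\mathbb F_2)\to\mathrm{Ext}_A^{s,u}(X^{>0},\mathbb F_2).\qquad∎$$

**Proof of Corollary C.** (1) Take $t_0=0$ in Theorem B. The case $s=1$ is immediate. For $s\ge2$, a nonzero class in $(Sq^0)^r\mathrm{Ext}^{s,*}$ has degree $u=2^ru'$ with $u'\ge2$. Hence $\alpha(u-1)\ge r+1=2s-3$.

(2) Suppose $\mathrm{Ext}^{s,t}\ne0$ and $t\ge2^{4s^2}$. By Theorem A, some one in the expansion of $t$ is followed by at least $2s$ zeros. So $t=t_0+2^nu$ with $n\ge1$, $t_0<2^n$, and $u$ a positive multiple of $2^{2s-1}$. If $t_0=0$, Theorem B identifies $\mathrm{Ext}^{s,t}$ with $\mathrm{Ext}^{s,u}$ through $(Sq^0)^n$. If $t_0>0$, it identifies $\mathrm{Ext}^{s,t}$ with a sum of tensor products having $0<i,j<s$. Now induct on $s$ and $t$.

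(3) The May spectral sequence [May] starts from a polynomial algebra on classes of homological degree one and internal degrees $2^j(2^i-1)$. At most $(4s^2)^2$ of these have degree less than $2^{4s^2}$. This gives the bound $B(s)=(2s)^{4s}$ for $t<2^{4s^2}$. For larger $t$, use the induction in (2) and the inequality
$$\sum_{0<i<s}B(i)B(s-i)\le B(s)\sum_{0<i<s}\binom si^{-4}\le B(s).$$

(4) An exceptional $n<2^N$ gives $s<(\frac14-\varepsilon)N$ and $t=n+s<2^{N+1}$ with $\alpha(t)<(\frac12-2\varepsilon)N$. The binomial tail bound allows only $O(2^{(1-\delta)N})$ such $t$, for some $\delta>0$. Each $t$ arises from at most $N$ values of $n$. ∎

## 5. The Künneth formula for the hit problem

Put $P(U)=H^*(BU)$ and $\omega_U=\Sigma^{\dim U}P(U)$, so that $H(U)_t$ is dual to $Q(\omega_U)_t$. Let $\Delta_U$ be the product of the nonzero linear forms on $U$. In coordinates $x_1,\dots,x_j$, it is the Moore determinant $\det(x_a^{2^{r-1}})_{1\le a,r\le j}$.

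Kameko's map $\kappa$ sends $x_1\cdots x_jf^2$ to $f$ and kills monomials having an even exponent. It is an $A$-linear surjection $\omega_U\to\Phi\omega_U$, and $\kappa(g^2f)=g\,\kappa(f)$. Moreover,
$$\kappa^r(g\,\omega_U)=\omega_U\qquad\text{if }g\ne0\text{ and }\deg g<2^r.\tag{6}$$
Indeed, if $\prod x_a^{c_a}$ occurs in $g$, then $\kappa^r(g\prod x_a^{2^r-1-c_a}f^{2^r})=f$.

We use two classical theorems. Let $\dim U\le k$, where $k\geq1$.

* **Wood [W].** $Q(\omega_U)_t=0$ if $\alpha(t)>\dim U$.
* **Kameko [K].** The map $\kappa:Q(\omega_U)_T\to Q(\omega_U)_{T/2}$ is bijective if $T$ is a positive multiple of $2^k$.

The plan is to filter $P(V)$ with one quotient for each subspace $U$. We bound the contribution of each quotient, and then show that the product map is injective.

### 5.1. Twisted forms of the theorems of Wood and Kameko

Say that a polynomial has *weight at most $w$* if it is a sum of products of at most $w$ factors $\ell^{2^i}$, with $\ell$ linear. Steenrod operations and squaring do not increase weight, and weight is subadditive under products. A nonzero homogeneous $f$ of weight at most $w$ satisfies $\alpha(\deg f)\le w$.

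Let $M$ be a $P(U)$-module with a compatible $A$-action. Suppose it is generated over $P(U)$ by an $A$-submodule $Z$ concentrated in degrees $z$ with $\alpha(z)\le w$. Then
$$Q(\Sigma^{\dim U}M)_t=0\qquad\text{if }\alpha(t)>\dim U+w.\tag{7}$$
To see this, write $\Sigma^{\dim U}M$ as a quotient of $\omega_U\otimes Z$, filter $Z$ by degree, and apply Wood's theorem.

**Lemma 5.1.** Given $k$ and $D$, there is a constant $C$ with the following property. Let $\dim U\le k$, and let $G$ be a product of at most $D$ nonzero linear forms on $U$. Let $e=2^n$, and let $T$ be a positive multiple of $2^Ce$. Then:

1. $Q(G^e\omega_U)_{T-c}=0$ for $1\le c\le De$;
2. $\dim Q(G^e\omega_U)_T=\dim Q(\omega_U)_T$.

*Proof.* The polynomial $G^e$ has weight at most $D$, so part 1 follows from (7) and (2).

For part 2, put $j=\dim U$ and $P=P(U)$. Let $J_i\subset P$ be the span of the monomials with at most $i$ odd exponents. It is stable under $A$ and under multiplication by squares. We have
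$$J_i/J_{i-1}=\Sigma^i\Phi\big(P^{\oplus\binom ji}\big),\qquad J_{j-1}=\ker\kappa.$$
For an $A$-invariant homogeneous ideal $I$, define $I(i)\subseteq P^{\oplus\binom ji}$ by $(I\cap J_i)/(I\cap J_{i-1})=\Sigma^i\Phi I(i)$. Note that $\kappa(I)$ is again an invariant homogeneous ideal.

*Claim.* Suppose each $I(i)$ is generated over $P$ by homogeneous vectors whose entries have weight at most $w$. Then
$$\kappa:Q(I\omega_U)_T\to Q(\kappa(I)\omega_U)_{T/2}$$
is bijective whenever $T>0$ is divisible by a sufficiently large power of 2, depending only on $k$ and $w$.

To prove the claim, filter the kernel of $I/E^+I\to\Sigma^j\Phi\kappa(I)$ by the images of $I\cap J_i$ for $i<j$. The quotients are $\Sigma^i\Phi M_i$, where $M_i$ is a quotient of $I(i)$. It suffices to show that $Q(\Sigma^{j+i}\Phi M_i)_T=0$.

Take linearly independent linear forms $y_0,\dots,y_i$, and let $\delta$ be the product of the nonzero forms in their span. The matrix $(\rho_ry_a)_{1\le r\le i+1,\ 0\le a\le i}$ has square entries and determinant $\delta^2$. By Cramer's rule there are derivations $D_a=\sum_rc_{ar}^2\rho_r$ with $D_ay_a=\delta^2$ and $D_ay_b=0$ for $b\ne a$. They map $I$ into $E^+I$, and $J_l$ into $J_{l-1}$.

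For $f\in I$, expanding $D_a(y_af)$ gives $\delta^2f\equiv y_aD_af$ modulo $E^+I$. Hence, for $f\in I\cap J_i$,
$$\delta^{2(i+1)}f\equiv y_0\cdots y_i\,D_0\cdots D_if=0\pmod{E^+I}.$$
Thus every such $\delta^{i+1}$ annihilates $M_i$.

Now suppose a subquotient $M$ of $M_i$ is a module over $P(U')$, where $U'\subseteq U$ and $\dim U'>i$. Choose the $y_a$ independent on $U'$, and write $\delta^{i+1}=\ell_1\cdots\ell_h$. The $A$-submodules $\ell_1\cdots\ell_aM$ filter $M$, and each quotient is a module over $P(U'')$ for a hyperplane $U''\subset U'$.

Starting with $U'=U$ and repeating, we filter $M_i$ by modules $M'$ over rings $P(U')$ with $\dim U'\le i$. Each $M'$ is generated by the original generators multiplied by at most $k^22^k$ linear forms. Therefore (7) applies to $M'$ with $w'=w+k^22^k$. If $Q(\Sigma^{j+i}\Phi M')_T\ne0$, we obtain
$$\alpha(T-c)\le k+w',\qquad\text{where }c=j+i-2\dim U'\in[1,2k].$$
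By (2), this is impossible when $T$ is sufficiently divisible. The claim follows.

Apply the claim successively to the ideals $I_r=\kappa^r(G^eP)$. For $r<n$, the ideal $I_r$ is generated by the square $G^{2^{n-r}}$. Then $I_r(i)=G^{2^{n-r-1}}P^{\oplus\binom ji}$, and we may take $w=D$. For $n\le r\le n+D$, the ideal $I_r=\kappa^{r-n}(GP)$ belongs to a finite list depending only on $k$ and $D$. Since $P$ is noetherian, one value of $w$ serves for this list. Finally, $I_{n+D}=P$ by (6). Thus
$$Q(G^e\omega_U)_T\cong Q(\omega_U)_{T/2^{n+D}},$$
and Kameko's theorem finishes the proof. ∎

### 5.2. The contribution of one subspace

**Lemma 5.2.** With $\Delta=\Delta_U$, we have
$$\Delta^{2^{n+2}}\omega_U\cap\ker\kappa^n\ \subseteq\sum_{i<n,\ r\ge2}\rho_{r,i}\,\omega_U.$$

*Proof.* We induct on $n$, the case $n=0$ being trivial. Let $f$ belong to the left side. Then $\kappa^{n-1}f=\Delta^8g$ with $\kappa g=0$. Every monomial of $g$ has an even exponent, so $g$ is a sum of partial derivatives $\partial_ag_a$.

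The matrix $(\rho_rx_a)$, with $2\le r\le\dim U+1$, has determinant $\Delta^4$. So $\Delta^4\partial_a$ is a combination of these $\rho_r$ with square coefficients. It follows that $\Delta^8g=\sum_{r\ge2}\rho_r(\Delta^4h_r)$ for some $h_r$.

Choose $f_r$ with $\kappa^{n-1}f_r=h_r$. Then
$$f-\sum_r\rho_{r,n-1}\big(\Delta^{2^{n+1}}f_r\big)\ \in\ \Delta^{2^{n+1}}\omega_U\cap\ker\kappa^{n-1},$$
and the induction hypothesis applies. ∎

**Lemma 5.3.** Given $k$ and $D$, there is a constant $C$ with the following property. Let $U,G,e,T$ be as in Lemma 5.1, and suppose $\Delta_U$ divides $G$. Let $B$ be a finite $A$-module concentrated in degrees $[0,ke]$, and let $0\le t_0<e$. Then
$$\dim Q(G^e\omega_U\otimes B)_{T+t_0}\le\dim Q(\omega_U)_T\cdot\dim Q(B)_{t_0}.$$

*Proof.* Take $C$ from Lemma 5.1, with $D$ replaced by $D+2^{k+2}+k+1$. Put $X=G^e\omega_U$ and $X'=\Delta_U^{4e}X$. We first prove two facts.

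*(a) $Q(X/X')_{T+c}=0$ for $0\le c<e$.*

Insert the linear factors of $\Delta_U^4$ one at a time. This filters $X/X'$ by modules $K^e\omega_U/\ell^eK^e\omega_U$, where $K$ is a product of at most $D+2^{k+2}$ nonzero linear forms. Since $\Delta_U$ divides $K$, we can write $K=\ell^hK'$ with $h\ge1$ and $\ell\nmid K'$. Filtering further by powers of $\ell$ gives the quotients
$$\Sigma^{1+he+i}\,(K'|_{U'})^e\,\omega_{U'},\qquad U'=\ker\ell,\quad0\le i<e.$$
Since $1\le1+he+i-c\le(h+1)e$, Lemma 5.1(1) proves (a).

*(b) $X'_{T+c}\subseteq(A^+)^2X$ for $0<c<e$.*

An element of $X'_{T+c}$ has the form $G^ef$, with $f\in\Delta_U^{4e}\omega_U$. The degree of $f$ is not divisible by $e$, so $\kappa^nf=0$ and Lemma 5.2 applies. For $i<n$, the operation $\rho_{r,i}$ commutes with multiplication by $G^e$. For $r\ge2$ it is decomposable, because its degree is not a power of 2. This proves (b).

Together, (a) and (b) show that $Q(X)_{T+c}=0$ for $0<c<e$.

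Now let $\theta$ be a functional on $(X\otimes B)_{T+t_0}$ that vanishes on hit elements. With $\chi$ the antipode of $A$, it satisfies
$$\theta(ax\otimes b)=\theta(x\otimes\chi(a)b).\tag{8}$$
Let $\theta_c$ be its restriction to $X_{T+c}\otimes B_{t_0-c}$. Filtering $B^{>t_0}$ by degree and using Lemma 5.1(1) gives $Q(X\otimes B^{>t_0})_{T+t_0}=0$. So $\theta_c=0$ for $c<0$. By (8), $\theta_0(x\otimes b)=0$ whenever $x$ is hit.

Suppose $c>0$ is minimal with $\theta_c\ne0$. Then $c\le t_0<e$. Choose $b$ such that $\eta=\theta_c(-\otimes b)$ is nonzero. For homogeneous $a\in A^+$, equation (8) shows that $\eta(ax)=0$ unless $\deg a=c$. When $\deg a=c$, it shows that $\eta(ax)=0$ if $x$ is hit. Therefore $\eta$ vanishes on $(A^+)^2X$, and hence on $X'$ by (b).

For $\deg a=c$, the functional $x\mapsto\eta(ax)$ on $X_T$ now vanishes both on $X'$ and on hit elements. By (a) it is zero. So $\eta$ factors through $Q(X)_{T+c}=0$, which is a contradiction.

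Thus $\theta=\theta_0$. By (8), it factors through $Q(X)_T\otimes Q(B)_{t_0}$. Now apply Lemma 5.1(2). ∎

### 5.3. A filtration indexed by subspaces

For a space $Y$ of linear forms, let $Y^{[e]}$ be the ideal generated by their $e$th powers.

**Lemma 5.4.** Let $\dim V=k$ and $e=2^n$. Then $\omega_V$ has a finite $A$-module filtration with one quotient for each subspace $U\subseteq V$. That quotient is
$$G_U^e\,\omega_U\otimes B_U,\qquad B_U=\omega_{V/U}\big/(U^\perp)^{[e]}\omega_{V/U},$$
where $G_U$ is divisible by $\Delta_U$ and is a product of fewer than $2^k$ nonzero linear forms on $U$.

*Proof.* Consider pairs $(Y,G)$, where $Y\subseteq V^*$ is a subspace and $G$ is a product of distinct linear forms outside $Y$. Put $M(Y,G)=G^e\cdot(P(V)/Y^{[e]})$. Note that $G$ is not a zero divisor modulo $Y^{[e]}$.

Suppose $\ell\notin Y$ and no factor of $G$ lies in $\ell+Y$. Then there is an exact sequence of $A$-modules
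$$0\to M(Y,G\ell)\to M(Y,G)\to M(Y+\mathbb F_2\ell,G)\to0.$$
Start from $(0,1)$ and subdivide in this way for as long as possible. We obtain a finite binary tree whose leaves index a filtration of $P(V)$. At a leaf $(Y,G)$, every nonzero coset of $Y$ contains a factor of $G$.

A subspace $Y_0\subseteq V^*$ determines a path through the tree: enlarge $Y$ exactly when $\ell\in Y_0$. At the end of this path, $Y\subseteq Y_0$ and no factor of $G$ lies in $Y_0$. This forces $Y=Y_0$. Conversely, each leaf $(Y,G)$ is the end of the path determined by $Y$. So each subspace occurs at exactly one leaf.

At the leaf with $Y=U^\perp$, choose a complement to $U$ and put $G_U=G|_U$. Since $e$ is a power of 2, we have $G^e\equiv G_U^e$ modulo $Y^{[e]}$. This gives the stated tensor decomposition. ∎

### 5.4. Proof of Theorem D

Put $e=2^n$. Since $t_0<e$, we have $Q(B_U)_{t_0}=Q(\omega_{V/U})_{t_0}$. For suitable $C(k)$, Lemmas 5.3 and 5.4 and the right exactness of $Q$ give
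$$\dim H(V)_{t_0+T}\le\sum_U\dim H(V/U)_{t_0}\cdot\dim H(U)_T.$$
It remains to show that the product map is well defined, equivariant and injective.

We may assume $C(k)\ge2k$. Put $r=n+k$. By Kameko's theorem, each $z\in H(U)_T$ has the form $z'\circ\kappa^r$. In the divided power algebra $H_*(BU)$, it is therefore a sum of monomials with all exponents congruent to $-1$ modulo $2^r$. Hence $z\cdot H_i(BU)=0$ for $0<i<2^r$.

Lift $y\in H(V/U)_{t_0}$ to $\tilde y\in H_*(BV)$ using a complement to $U$. The product $\tilde yz$ is $A$-annihilated. Two such lifts have degree less than $2^r$ and differ by an element of the ideal generated by $H_{>0}(BU)$. So $\tilde yz$ is independent of the complement. The product map is thus well defined and $GL(V)$-equivariant.

Suppose its kernel contains a nonzero element, and choose $U$ maximal among the subspaces at which that element has a nonzero component. Write this component as $\sum y_i\otimes z_i$. Let $G$ be the product of the linear forms on $V$ that do not vanish on $U$.

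For a linear form $\ell$, cap product with $\ell^e$ is a derivation of $H_*(BV)$ that kills classes of degree less than $e$. So, for a term belonging to any subspace $U'$,
$$G^e\cap(\tilde yz)=\tilde y\cdot\big((G|_{U'})^e\cap z\big).$$
We have $G|_{U'}=0$ unless $U'\supseteq U$. By maximality of $U$, it follows that $\sum y_i\otimes((G|_U)^e\cap z_i)=0$.

Finally, $(G|_U)^e$ is nonzero and has degree less than $2^r$. By (6), cap product with it is injective on functionals of the form $z'\circ\kappa^r$. Hence $\sum y_i\otimes z_i=0$, a contradiction. ∎

**Example.** Take $k=5$, $t_0=4$ and $T=2^N$ with $N$ large. For $\dim U=1,2,3,4$, the spaces $H(V/U)_4$ have dimensions $1,3,1,1$, and the spaces $H(U)_T$ have dimensions $1,1,3,21$. So the number of $A$-generators of $\mathbb F_2[x_1,\dots,x_5]$ in degree $2^N-1$ is
$$31+155\cdot3+155\cdot3+31\cdot21=1612.$$
This agrees with the value found by explicit computation and recorded in [S2].

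## 6. The transfer

**Proof of Theorem E.** Enlarge $C(k)$ so that $C(k)\ge2k$, and take $GL(V)$-coinvariants in Theorem D. The group is transitive on subspaces of each dimension, and the stabilizer of $U$ acts on its summand through $GL(V/U)\times GL(U)$. Hence the source of the transfer satisfies a Künneth formula with respect to Singer's product.

The target satisfies the same formula by Theorem B, applied both to $t_0$ and to $0$. Since the transfer is multiplicative, we obtain an isomorphism of linear maps
$$Tr^{k,\,t_0+T}\ \cong\ \bigoplus_{i+j=k}Tr^{i,t_0}\otimes Tr^{j,T}\tag{9}$$
whenever $t_0<2^n$ and $T$ is a positive multiple of $2^{n+C(k)}$.

(1) By Wood's theorem and Theorem A, we need only consider $t$ with $\alpha(t)<2k$. Every sufficiently large such $t$ contains a run of more than $C(k)$ zeros. If the run is at the end of the expansion, Kameko's theorem and Theorem B allow us to replace $t$ by $t/2$. Otherwise, Theorem D and (9) apply with $t_0,T>0$, and all nonzero terms involve ranks less than $k$. Induction proves the assertion.

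(2) The map $Tr^{1,2^N}$ is an isomorphism onto $\mathbb F_2h_N$. By (9), $Tr^{k,t_0}$ is therefore a direct summand of $Tr^{k+1,t_0+2^N}$ for every sufficiently large $N$. Its kernel and cokernel persist as direct summands. Now iterate.

(3) We show that for every $k\ge4$ there is a class $x\in\mathrm{Ext}^{k,*}$ none of whose $Sq^0$-iterates lies in the image of the transfer. For $k=4$, the class $g_1$ has this property by [BHH].

Suppose $x\in\mathrm{Ext}^{k,t_0}$ has it. Choose $n$ with $t_0<2^n$, and choose $N\ge n+C(k+1)$. For every $i\ge0$, formula (9) applies in rank $k+1$ and degree $2^it_0+2^{N+i}$. It shows that
$$(Sq^0)^i(xh_N)=\big((Sq^0)^ix\big)\,h_{N+i}$$
is not in the image of the transfer. This completes the induction. Such a class represents an element of the localization that lies outside the image of the localized transfer. ∎
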